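\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\re}{\operatorname{Re}}

\title{Virtual homological eigenvalues and algebraic units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K20; Secondary 57K32, 57M10}
\keywords{homological eigenvalue, finite cover, algebraic unit, linking number}

\begin{document}

\begin{abstract}
Given any pseudo-Anosov automorphism of a closed orientable surface, we determine which numbers are homological eigenvalues of lifts of its iterates to finite covers. They are exactly the algebraic units.

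This follows from a realization theorem for the automorphism itself. There is an open annulus around the unit circle such that every monic integer polynomial with constant term $\pm1$ and with all roots in the annulus divides the homological characteristic polynomial of some lift.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f\colon S\to S$ is an orientation-preserving pseudo-Anosov automorphism of a closed, connected, oriented surface, and $\lambda>1$ is its stretch factor. If $f'$ is a lift of $f$ to a connected finite cover $S'$, the eigenvalues of $f'_*$ on $H_1(S';\C)$ are called \emph{virtual homological eigenvalues} of $f$.

The known results about these numbers concern their size. C.~T.~McMullen \cite{McM} conjectured that one of them always lies off the unit circle. Y.~Liu \cite{Liu20} proved this, and A.~Hadari \cite{Had} independently treated surfaces with boundary. In the other direction, every virtual homological eigenvalue $\alpha$ satisfies
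\begin{equation}\label{necessary}
\lambda^{-1}\le|\alpha|\le\lambda,
\end{equation}
with a uniform gap if $f$ has a singularity of odd order \cite{McM}. Along cofinal sequences of regular covers, the normalized sum of $\log^+|\alpha|$ is bounded in terms of the volume of the mapping torus, by work of T.~T.~Q.~L\^e \cite{Le}. Liu \cite{Liu22} bounds the corresponding square sum in terms of the Weil--Petersson translation length.

Here we ask which numbers actually occur. There are two evident restrictions: $\alpha$ must be an algebraic unit, and all its Galois conjugates must satisfy \eqref{necessary}. We show that, after the annulus is narrowed, there is no other.

\begin{theorem}\label{main}
There is a constant $\Lambda>1$, depending on $f$, with the following property. Suppose that $A\in\mathrm{GL}(n,\Z)$ is diagonalizable over $\C$, and that all its eigenvalues lie in the annulus
$$\Lambda^{-1}<|z|<\Lambda.$$
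Then there are a connected regular finite cover $S'$ of $S$, a lift $f'$ of $f$, and a surjection $H_1(S';\Q)\to\Q^n$ which intertwines $f'_*$ with $A$.

In particular, every monic integer polynomial with constant term $\pm1$ and with all roots in this annulus divides the characteristic polynomial of some $f'_*$.
\end{theorem}

The restriction on size disappears for iterates, and we obtain a complete description.

\begin{corollary}\label{iterates}
Let $A\in\mathrm{GL}(n,\Z)$ be diagonalizable over $\C$. For every sufficiently large $L$, the conclusion of Theorem~\ref{main} holds for $A$ and a lift of $f^L$. Hence a complex number is a virtual homological eigenvalue of some iterate of $f$ if and only if it is an algebraic unit.
\end{corollary}

For example, every Salem number occurs for a lift of an iterate of every $f$. Since every annulus around the unit circle contains all the conjugates of some non-cyclotomic unit, Theorem~\ref{main} also contains McMullen's conjecture for $f$, which is not used in the proof. If $A$ in Corollary~\ref{iterates} is hyperbolic, a theorem of J.~Franks \cite{Fra} gives a continuous map $S'\to\R^n/\Z^n$, surjective on rational first homology, which semiconjugates the lift to $A$.

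The closest earlier realization theorems are due to H.~Sun. A closed hyperbolic $3$--manifold virtually contains any finite abelian group in its first homology \cite{SunT}, and virtually dominates any closed oriented $3$--manifold \cite{SunD}. The second result produces prescribed quotients of Alexander modules, but for cohomology classes created by the construction. In Theorem~\ref{main} the fibration is given in advance, and this is why an obstruction such as \eqref{necessary} appears.

We do not determine the best value of $\Lambda$. It is at most the supremum of the virtual homological spectral radii of $f$, and it is natural to ask whether the two are equal. We also make no claim about the degrees of the covers.

We now describe the argument. Let $M$ be the mapping torus of $f$. We need a finite cover of $M$ with nonzero first cohomology in the rank one local system determined by $\alpha$. We cut a regular cover along the preimage of a quasi-Fuchsian surface. The cut manifold has negative Euler characteristic, so it carries many twisted classes. It suffices to find finitely many of them whose boundary values match in pairs, since copies of the cut manifold can then be glued accordingly.

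We solve the matching problem by a local-to-global argument. It requires a norm at each place of a number field containing $\alpha$, which induces the same norm on all boundary components. The units enter at the finite places, and the annulus enters at the infinite places. Local-to-global principles of this kind, for finitely supported distributions with linear constraints, were introduced by J.~Ellenberg and W.~Hardt \cite{EH} in their work on Smyth's conjecture. We prove the version that we need.

Two topological results supply the norms. The first says that, in suitable covers, the linking pairings between elevations of the surface span all bilinear forms on its twisted homology. Its proof uses the suspension flow. The second produces a surface whose twisted Seifert form has nonzero signature. Its proof uses eta invariants.

Section~\ref{Sec-prelim} sets up the surfaces and covers. The two topological results occupy Sections~\ref{Sec-link} and~\ref{Sec-sign}. The norms are constructed in Section~\ref{Sec-norms}, and the matching problem is solved in Section~\ref{Sec-match}. Section~\ref{Sec-proof} deduces Theorem~\ref{main} and Corollary~\ref{iterates}.

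\section{Preliminaries}\label{Sec-prelim}

The mapping torus $M$ is a closed hyperbolic $3$--manifold. Finite covers of $M$ are connected unless stated otherwise, and convex cocompact subgroups of $\pi_1(M)$ are understood to have infinite index. Such subgroups are separable and are virtual retracts \cite{Ag13,HW,Wise}.

\subsection{Twisted cohomology}
Let $\phi\colon\pi_1(M)\to\Z$ be the fibered class. If $X$ is a space with a map to $M$, and $z$ is a unit of a commutative ring, then $H^*(X;z)$ denotes cohomology in the rank one local system with monodromy $z^\phi$. We write $H^*(X;\chi z)$ when it is further twisted by a character $\chi$.

Every finite cover $M'$ is fibered. By the Wang sequence, $H^*(M';t)=0$ over $k(t)$ for any field $k$. Likewise, for a fixed complex character $\chi$, we have $H^*(M';\chi z)=0$ for all but finitely many $z\in\C^\times$. The exceptions are algebraic if $\chi$ has finite order.

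\subsection{Walls}
\begin{definition}
A \emph{wall} in a finite cover $M'$ is a closed, connected, embedded, cooriented quasi-Fuchsian surface $\Sigma$, whose group $C$ has the following property. For every $g\in\pi_1(M')\setminus C$, the subgroups $C$ and $gCg^{-1}$ generate their free product, and this product is convex cocompact.
\end{definition}

In particular, $C$ is malnormal. The components of the preimage of a wall in a finite cover, called its \emph{elevations}, are again walls. The components of its preimage in $\Hy$ are called \emph{planes}. The restriction of $\phi$ to $C$ is nonzero, since a closed surface subgroup of $\pi_1(S)$ has finite index there.

The next lemma is a variant of Agol's construction in \cite{Ag08}.

\begin{lemma}\label{tower}
There is a finite cover $M_1$ of $M$ with a finite collection of walls, such that the following holds for every finite cover $M'_0$ of $M_1$. Define $M'_{n+1}\to M'_n$ by the mod $2$ intersection numbers with all elevations of these walls to $M'_n$. Then the covers $M'_n\to M'_0$ are regular, and $\bigcap_n\pi_1(M'_n)=1$.
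\end{lemma}

\begin{proof}
The group $\pi_1(M)$ acts freely and cocompactly on the CAT(0) cube complex dual to finitely many immersed quasi-Fuchsian surfaces \cite{KM,BW}. By separability, in some regular cover $M_1$ each elevation is two-sided, and the distinct translates of its convex hull are very far apart. The elevations are then walls, by the Klein combination theorem. By \cite{Ag13,HW} we may also assume that the quotient complex is $C$--special. Thus, labeling hyperplanes by their $\pi_1(M_1)$--orbits turns geodesic edge paths into reduced words in a right-angled Coxeter group, where distinct labels commute exactly when hyperplanes with those labels cross.

Put $G_n=\pi_1(M'_n)$. These groups are normal in $G_0$ by construction. Suppose that $1\ne g\in\bigcap_nG_n$, and let $P_1,\dots,P_r$ be the hyperplanes crossed in order by a geodesic from a vertex $x$ to $gx$. Choose $n$ so that their partitions by $G_n$--orbits and by $G_{n+1}$--orbits coincide. Each part has even size, since $g\in G_{n+1}$.

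Take $P_i,P_j$ in the same part with $j-i>0$ minimal. As the word is reduced, there is an $l$ between $i$ and $j$ such that no $G_n$--translate of $P_l$ meets $P_j$. By minimality, $P_l$ is the only member of its part between $P_i$ and $P_j$. Choose $h\in G_{n+1}$ with $hP_i=P_j$, and let $y$ be the point where the geodesic crosses $P_i$. Follow the geodesic from $y$ to $P_j$, and continue within $P_j$ to $hy$. This path crosses the $G_n$--orbit of $P_l$ exactly once, contradicting $h\in G_{n+1}$.
\end{proof}

For the remainder of this section and the next, fix a wall $\Sigma$ in a finite cover $M_0$. Write $G=\pi_1(M_0)$, and let $\widetilde\Sigma$ be the plane stabilized by $C$. For a finite quotient $Q=G/G_Q$, let $M_Q$ be the corresponding cover, and let $\Sigma_Q\subset M_Q$ be the image of $\widetilde\Sigma$. Put $C_Q=C\cap G_Q$ and $\bar C=C/C_Q$.

\begin{lemma}\label{separate}
Let $R>0$. Every finite quotient of $G$ factors through a finite quotient $Q$ such that:
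\begin{enumerate}
\item distinct planes at distance at most $R$ project to distinct elevations in $M_Q$;
\item two planes within distance $R$ of $\widetilde\Sigma$ project to the same elevation only if they differ by an element of $C_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the normal closure in $G$ of a sufficiently deep finite-index normal subgroup of $C$. We may assume that $W$ dies in the given quotient. By Wise's malnormal special quotient theorem \cite{Wise,AGM}, the group $G/W$ is virtually special, hence residually finite.

We use the following case of a theorem of Groves and Manning \cite[Section~6]{GM}. Let $g_1,g_2\in G$, let $T\subset C$ be finite, and suppose that $1\notin g_2^{-1}(C\setminus T)g_1C$. Then, for all sufficiently deep fillings, $W$ is disjoint from $g_2^{-1}\big(C\setminus(W\cap C)T\big)g_1C$.

The planes within distance $R$ of $\widetilde\Sigma$ correspond to finitely many double cosets $CgC$. Apply the statement with $T=\emptyset$ to representatives of distinct double cosets. Apply it with $T=\{1\}$ to $g_1=g_2\notin C$, using malnormality. This gives (1) and (2) for $G/W$. The image of $C$ there is finite, so these properties amount to finitely many inequalities, which survive in a finite quotient.
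\end{proof}

\subsection{Cutting along a wall}
Let $N_Q$ be the result of cutting $M_Q$ along all elevations of $\Sigma$. It may be disconnected. Let $\Sigma_Q^\pm$ be the two copies of $\Sigma_Q$ in its boundary, and put
$$V_Q(z)=H^1(N_Q;z),\qquad U_Q(z)=H^1(\Sigma_Q;z).$$
For $q\in Q$, define $p_q^\pm\colon V_Q(z)\to U_Q(z)$ by restricting $q^*v$ to $\Sigma_Q^\pm$. We call $p_q^+v-p_q^-v$ the \emph{jump} of $v$ at $q\Sigma_Q$.

Suppose that $z$ lies in a field, and that
\begin{equation}\label{regular}
H^*(M_Q;z)=0,\qquad H^0(\Sigma_Q;z)=H^2(\Sigma_Q;z)=0.
\end{equation}
The Mayer--Vietoris sequence then shows that $H^2(N_Q;z)=0$, and that there is a unique class with arbitrarily prescribed jumps. For $q\notin\bar C$, define $\Gamma_q\in\mathrm{End}\,U_Q(z)$ by $\Gamma_qx=p_q^\pm v$, where $v$ has jump $x$ at $\Sigma_Q$ and no other jump.

\begin{definition}
We call $z$ \emph{linked} for $Q$ if \eqref{regular} holds and the operators $\Gamma_q$ span $\mathrm{End}\,U_Q(z)$. We call it \emph{strongly linked} if, in addition, restriction to any two distinct boundary components maps $V_Q(z)$ onto $U_Q(z)\oplus U_Q(z)$.
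\end{definition}

If $z$ is linked, every $p_q^\pm$ is surjective.

\section{Linking numbers between elevations of a wall}\label{Sec-link}

This section shows that a jump at one elevation can have an arbitrary effect on the others.

\begin{theorem}\label{ample}
Every finite quotient of $G$ factors through a finite quotient $Q$ with the following properties.
\begin{enumerate}
\item There is a number $d$ such that, for every field $k$, all but at most $d$ elements of $k^\times$ are linked.
\item All nonzero complex numbers, except finitely many algebraic ones, are strongly linked.
\end{enumerate}
\end{theorem}

We call such a quotient \emph{ample}. It suffices to arrange that $t$ is linked over $k(t)$ for every $k$, and strongly linked over $\Q(t)$. Indeed, these properties survive specialization away from the zeros of certain minors, whose degrees are bounded independently of $k$. Condition \eqref{regular} always holds for $t$. We extend scalars to $k((t^{-1}))$, with the non-Archimedean absolute value $|t|=2$.

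\subsection{Crossings and leaves}
Identify $\Hy$ with $\widetilde S\times\R$, where $g$ acts by $(p,s)\mapsto(gp,s+\phi(g))$. We call $s$ the \emph{height}. Since the height is coarsely Lipschitz, the flow lines $\{p\}\times\R$ are uniform quasigeodesics. Their endpoints $e^\pm(p)$ depend continuously and equivariantly on $p$. The map $e^+$ is constant on stable leaves, and $e^-$ is constant on unstable leaves; compare \cite{CT}.

Fix a nonsingular point $o\in\widetilde S$ and an element $\gamma\in G$ with $\phi(\gamma)>0$ which fixes $o$ and its four half-leaves. Orient the stable leaf $\ell^+$ and the unstable leaf $\ell^-$ through $o$. They contain no singular points, and the $G$--translates of either one are dense.

A \emph{model} is a pair $(H,Z)$, where $H<G$ is convex cocompact and $Z$ is a simply connected $2$--complex with a free cocompact $H$--action and an equivariant map to $\Hy$. After a perturbation, the edges project to polygonal paths in $\widetilde S$ in general position with respect to the singular points, the translates of $\ell^\pm$, and the translates of one another. The basic example is $(C,\widetilde\Sigma)$. Write $D_H$ for the domain of discontinuity. The Morse lemma gives the following fact.

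\smallskip
\noindent(F) \emph{For each compact set $\mathcal K\subset\Hy\cup D_H$, there is a ball met by every forward flow segment or ray from $Z$ to $\mathcal K$. Until it reaches the ball, the segment stays uniformly close to $Z$. Only finitely many edges above any given height can flow into the ball.}
\smallskip

Give each cell $\sigma$ an integer height $h(\sigma)$, equivariantly. Chains are allowed to be infinite, and we use two norms:
$$\|X\|=\sup_\sigma|X_\sigma|\,2^{-h(\sigma)},\qquad\|Y\|=\sup_\sigma|Y_\sigma|\,2^{h(\sigma)}.$$
The first applies to chains denoted by $X$. The second applies to chains denoted by $Y$, and to all cochains. A chain or cochain is \emph{decaying} if the terms in its supremum tend to zero at infinity. The actions $g*X=t^{\phi(g)}gX$ and $g*Y=t^{-\phi(g)}gY$ are isometric, and cochains transform like $Y$. Invariant chains are twisted chains on the quotient, with mutually dual coefficients for $X$ and $Y$.

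Let $\cro(\sigma,\sigma')$ be the signed number of crossings of the projections of two edges at which $\sigma$ lies below $\sigma'$. Extend it bilinearly. The term belonging to $(\sigma,\sigma')$ has size at most $\|X\|\|Y\|2^{h(\sigma)-h(\sigma')}$. It therefore decays exponentially with the distance between the edges.

For disjoint twisted cycles $X,Y$ in $M_Q$, the sum of these terms over $G_Q$--orbits of pairs is the linking number $\lk(X,Y)$. Indeed, it is the intersection of $Y$ with the convergent $2$--chain swept out by $X$ under the forward flow, whose boundary is $X$ up to sign. By Poincar\'e duality, $\Gamma_q$ is the linking pairing between $\Sigma_Q$ and $q\Sigma_Q$. The automorphism $t\mapsto t^{-1}$ of $k(t)$ allows us to assign the two coefficient systems in either order.

If $ge^+(o)\in D_H$, respectively $ge^-(o)\in D_H$, put
$$a_g(X)=t^{-\phi(g)}\,X\cdot g\ell^+,\qquad b_g(Y)=t^{\phi(g)}\,Y\cdot g\ell^-,$$
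where the dot denotes intersection of projections in $\widetilde S$. By (F), $a_g$ is a decaying cocycle on $Z$.

\begin{lemma}\label{leaves}
For every model there are a constant $K$ and a finite union $\mathcal G$ of cosets $Hg$ with $ge^+(o)\in D_H$, both independent of $k$, such that every bounded $1$--cocycle $\omega$ on $Z$ can be written as
$$\omega=\delta\theta+\sum_{g\in\mathcal G}w_ga_g,\qquad\|\theta\|,\ |w_g|\le K\|\omega\|.$$
If $\omega$ is decaying, then $\theta$ is decaying and $w_g\to0$. If $\omega$ is invariant under a subgroup of $H$, so are $\theta$ and $g\mapsto w_g$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the $\R$--tree of stable leaves in $\widetilde S$, and let $\mathcal T_Z$ be the image of the $1$--skeleton of $Z$. Choose compact sets $\mathcal K\subset\operatorname{int}\mathcal K'$ in $D_H$ with $H\mathcal K=D_H$. By (F), the points of $\mathcal T_Z$ sent into $\mathcal K'$ by $e^+$ lie in a finite subtree $\mathcal T'$. Choose finitely many translates of $\ell^+$ in $\mathcal T'$, with endpoints in $\mathcal K'$, so densely that the closure of any complementary component meeting $(e^+)^{-1}\mathcal K$ is sent into $\operatorname{int}\mathcal K'$.

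Call the $H$--translates of these leaves which meet $\mathcal T_Z$ \emph{cuts}. The group $H$ permutes them freely, so they may be indexed as $g\ell^+$ with $g\in\mathcal G$ as in the statement. Call a component of $\mathcal T_Z$ minus the cuts a \emph{chamber} if it contains a point sent into $D_H$. A chamber meeting $(e^+)^{-1}\mathcal K$ is contained in one of the small components just chosen, by continuity of $e^+$ along arcs. Only finitely many cuts have endpoints in $\mathcal K'$. Thus chambers have relatively compact images in $D_H$, and form finitely many free $H$--orbits. Each cut separates two chambers. Assign a vertex of $Z$ to each chamber, equivariantly.

Assume $\|\omega\|=1$, and write $\omega=\delta u$ for a function $u$ on the vertices. Let $p$ be a point of the $1$--skeleton not lying over a cut. If it lies over a chamber, let $u^+(p)$ be the value of $u$ at the assigned vertex, and let $n(p)$ be the height of that vertex. Otherwise the forward ray of $p$ stays close to $Z$. In that case let $u^+(p)$ be the limit of $u$ at vertices near the ray, and put $n(p)=\infty$.

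Below, $K$ denotes various constants depending only on the model. By (F), the ray from $p$ stays close to $Z$ up to height $n(p)$, and passes close to the assigned vertex if there is one. Summing $\omega$ along an edge path which follows the ray gives
\begin{equation}\label{tail}
|u^+(p)-u(v)|\le K2^{-n}
\end{equation}
whenever $v$ is a vertex near the ray at height $n\le n(p)+K$. The same summation shows that $\theta=u-u^+$ is bounded, and is decaying if $\omega$ is.

Let $t^{-\phi(g)}w_g$ be the jump of $u^+$ across the cut $g\ell^+$. It is the sum of $\omega$ over an edge path, and these paths can be taken from finitely many $H$--orbits. This gives the stated properties of $w_g$.

It remains to check that $\delta u^+=\sum w_ga_g$ on an edge $\sigma$. For each $n$, the edge crosses only finitely many cuts with $\phi(g)\le n$. On each interval between these crossings, either $u^+$ is constant, or $n(p)\ge n-K$ throughout. In the second case, flow the interval up to height $n-K$. This gives a path near $Z$, so $u^+$ varies by at most $K'2^{-n}$ on the interval, by \eqref{tail} and the ultrametric inequality. Now let $n\to\infty$.
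\end{proof}

Reversing the flow gives the corresponding statement for the functionals $b_g$.

\begin{lemma}\label{product}
Let $(H,Z)$ and $(H',Z')$ be models, with $ge^+(o)\in D_H$ and $g'e^-(o)\in D_{H'}$. Put $g_N=g\gamma^Ng'^{-1}$. Then, with a fixed sign,
$$t^{N\phi(\gamma)}\cro(X,g_N*Y)\longrightarrow\pm a_g(X)\,b_{g'}(Y)\qquad(N\to\infty),$$
uniformly in $k$ and in chains $X$ on $Z$ and $Y$ on $Z'$ of norm at most one.
\end{lemma}

\begin{proof}
Translate the models so that $g=g'=1$. The left side becomes $\cro(X,\gamma^NY)$. For large $N$, the set $\gamma^NZ'$ lies in a small neighborhood of $e^+(o)$, and $\gamma^{-N}Z$ lies in a small neighborhood of $e^-(o)$. By (F) and its reverse, there are fixed balls $B,B'$ such that every flow segment from $Z$ to $\gamma^NZ'$ meets $B$ and $\gamma^NB'$. Hence, up to any prescribed error, only a finite set of pairs $(\sigma,\sigma')$ contributes, and this set is independent of $N$.

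For a fixed pair, $\gamma^N\sigma'$ eventually lies above $\sigma$. The map $\gamma$ stretches $\widetilde S$ along $\ell^+$ and contracts it along $\ell^-$. So, for large $N$, there is exactly one crossing of $\sigma$ with $\gamma^N\sigma'$ for each pair consisting of a crossing of $\sigma$ with $\ell^+$ and a crossing of $\sigma'$ with $\ell^-$. The signs multiply, and $\cro(\sigma,\gamma^N\sigma')=\pm(\sigma\cdot\ell^+)(\sigma'\cdot\ell^-)$.
\end{proof}

\subsection{Proof of Theorem \ref{ample}}
We show that the quotient in Lemma~\ref{separate} works when $R$ is large.

Apply Lemma~\ref{leaves} and its reverse to $(C,\widetilde\Sigma)$, obtaining $\mathcal G$, $\mathcal G'$ and $K$. For any $Q$, give the two twisted first homology groups of $\Sigma_Q$ their quotient norms. These spaces have orthonormal bases, since the valuation is discrete. A functional of norm at most one is represented by an invariant cocycle of norm at most one. It is therefore a combination of the $a_g$, or of the $b_{g'}$, with coefficients of size at most $K$. Consequently,
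\begin{equation}\label{frame}
\max_{g\in\mathcal G}|a_g(x)|\ge\|x\|/K,
\end{equation}
and every bilinear form of norm at most one is a combination of the $a_g\otimes b_{g'}$ with coefficients of size at most $K^2$. Any family of forms differing from these products by less than $K^{-2}$ still spans all bilinear forms.

By equivariance, we can choose one $N$ for which the error in Lemma~\ref{product} is less than $K^{-2}$ for all $g\in\mathcal G$ and $g'\in\mathcal G'$. The elements $g_N$ form finitely many double cosets, all different from $C$. Take $R$ so large that each $g_N\widetilde\Sigma$ is within distance $R$ of $\widetilde\Sigma$, and that pairs of edges at distance greater than $R$ contribute less than $K^{-2}2^{-N\phi(\gamma)}$ to a linking pairing.

By Lemma~\ref{separate}, among the $G_Q$--orbits of pairs of planes over $\Sigma_Q$ and $g_N\Sigma_Q$, only that of $(\widetilde\Sigma,g_N\widetilde\Sigma)$ has distance at most $R$. This pair has trivial stabilizer. Thus $t^{N\phi(\gamma)}\lk(x,g_N*y)$ differs from $\pm a_g(x)b_{g'}(y)$ by a form of norm less than $K^{-2}$. Hence $t$ is linked, over every field.

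Now let $k=\Q$. The values on the two sides of one elevation can be prescribed: first choose the jump there, and then adjust the values by jumps elsewhere. For two different elevations, it is enough by duality to prove the following.

\smallskip
\emph{If $x,x'$ are twisted homology classes on two different elevations, and $x+x'$ links trivially with every cycle on the remaining elevations, then $x=x'=0$.}
\smallskip

Call a decaying cycle $Y$ supported in a single plane a \emph{test cycle}. We first find one with some $b_{g'}(Y)\ne0$. Since $\Sigma$ has negative Euler characteristic, it has a nonzero twisted homology class. Write this as $\sum_{c\in C}c*y$ with $y$ a finite chain. Attach to each vertex of $\widetilde\Sigma$, equivariantly, an edge ray whose height decreases linearly. Adding these rays to $y$ with the coefficients of $\partial y$ gives a test cycle with the same sum of translates. The reverse of \eqref{frame} shows that some $b_{g'}$ is nonzero on it.

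By Lemma~\ref{product}, on any model each $a_g$ is now a limit, in norm, of functionals $\cro(\,\cdot\,,Y)$, where $Y$ is a test cycle on a plane far from the model.

Fix a base point on $\widetilde\Sigma$, and let $g$ range over representatives of $C\backslash\mathcal G$. We claim that there is a finite list of finite sums of test cycles with the following property. For each such $g$ and each plane $P\ne\widetilde\Sigma$, some member $Y$ of the list is supported on planes other than $\widetilde\Sigma$ and $P$, and satisfies
\begin{equation}\label{test}
|a_g(X)-\cro(X+X',Y)|<1/K
\end{equation}
for all cycles $X$ on $\widetilde\Sigma$ and $X'$ on $P$ of norm at most one.

First choose a test cycle satisfying \eqref{test} for $X'=0$. The cochain $\cro(\,\cdot\,,Y)$ is decaying on the union of all planes, so this $Y$ works for all but finitely many $P$. For each remaining $P$, the stabilizers of $\widetilde\Sigma$ and $P$ generate a convex cocompact free product $H$. Take as its model the corresponding tree of planes joined by edges. The cochain equal to $a_g$ on $\widetilde\Sigma$ and to zero on all other edges is a decaying cocycle. Lemma~\ref{leaves} for this model expresses $a_g(X)$ as a uniformly convergent sum of leaf functionals of $X+X'$. Truncate the sum and approximate each term by a test cycle. This proves the claim.

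Choose a ball about the base point which meets all planes used in the list, and outside which every $\cro(\,\cdot\,,Y)$ in the list has norm less than $1/K$. Take $R$ larger than its diameter.

Suppose that $x,x'$ violate the assertion. We may assume $\|x'\|\le\|x\|=1$. By \eqref{frame}, after a translation we may also assume that $x$ lies on $\Sigma_Q$ and that $|a_g(x)|\ge1/K$ for one of our representatives $g$. Lift $x+x'$ to an invariant cycle of norm one. By Lemma~\ref{separate}, its support meets the ball only in $\widetilde\Sigma$ and at most one other plane. By \eqref{test}, it has nonzero crossing number with a member $Y$ of the list whose planes project to other elevations. That number is the linking number with the sum of the $G_Q$--translates of $Y$, a contradiction. \qed

\section{A wall with nonzero signature}\label{Sec-sign}

Let $\Sigma$ be a wall in a finite cover $M'$, and let $\chi\colon\pi_1(M')\to\{\pm1\}$ be a character. If $H^*(M';\chi z)=0$, every $x\in H^1(\Sigma;\chi z)$ is the jump of a unique class on $M'$ cut along $\Sigma$. Let $\Gamma(z)x$ be the mean of its two boundary values. In suitable bases, $\Gamma(z)$ is a matrix of rational functions over $\Q$.

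For $|z|=1$, the intersection form $\Omega(x,y)=i\int_\Sigma x\cup\bar y$ is Hermitian and nondegenerate. We abbreviate $\Omega(x,x)$ to $\Omega(x)$, and similarly for other forms. By Stokes' theorem the two boundary values of a class have equal $\Omega$, so $\Gamma(z)$ is skew-adjoint for $\Omega$. The Hermitian form
$$\mathsf S(x,y)=i\,\Omega(\Gamma(z)x,y)$$
is, up to a real factor, the symmetrized twisted Seifert form of $\Sigma$.

Fix a transcendental number $z_0$ with $|z_0|=1$. Let $\epsilon_\Sigma$ be the character with values $\pm1$ given by intersection with $\Sigma$. A vector in the kernel of $\Gamma(z_0)$ gives a class in $H^1(M';\chi\epsilon_\Sigma z_0)=0$. Thus $\mathsf S$ is nondegenerate at $z_0$.

\begin{theorem}\label{signature}
There are a finite cover $M_0$ of $M$, a nonseparating wall $\Sigma\subset M_0$, and a character $\chi\colon\pi_1(M_0)\to\{\pm1\}$, for which $\mathsf S$ has nonzero signature at $z_0$.
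\end{theorem}

\begin{proof}
For a unitary character $\kappa$, let $\eta(M';\kappa)$ be the eta invariant of the twisted odd signature operator, and put $\rho(M';\kappa)=\eta(M';\kappa)-\eta(M';1)$. We use the following facts from \cite{APS}. On the boundary of a $4$--manifold over which $\kappa$ extends, $\rho$ is the difference between the ordinary and twisted signatures. Modulo $\Z$, it is a bordism invariant and is constant along paths of characters. For the nontrivial characters of the lens space $L(3,1)$, it takes the common value $\pm1/3$.

First we have
\begin{equation}\label{jump}
\eta(M';\chi\epsilon_\Sigma z_0)-\eta(M';\chi z_0)=\pm\operatorname{sign}\mathsf S.
\end{equation}
This is the usual calculation for a pushed-in Seifert surface; compare \cite{Viro}. Let $W$ be the complement in $M'\times[0,1]$ of a tubular neighborhood of $\Sigma\times\{1/2\}$. Twist $\chi z_0^\phi$ by $-1$ across $\Sigma\times[1/2,1]$. The ordinary signature of $W$ vanishes by additivity. The boundary component $\Sigma\times S^1$ has $\rho=0$, by reflection of the circle. Both ends are acyclic, so the twisted $H_2(W)$ is the twisted $H_1(\Sigma)$. Its classes are obtained by capping off the two push-offs of a cycle. The intersection form is a nonzero real multiple of the sum of the two linking pairings with push-offs, which gives \eqref{jump}. In particular, a wall with nonzero signature is nonseparating.

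Suppose that all these signatures vanish. In any tower from Lemma~\ref{tower}, the characters of $M'_{n+1}\to M'_n$ are products of characters $\epsilon_\Sigma$. By \eqref{jump}, the ratio $\eta(M'_n;z_0)/\mathrm{Vol}(M'_n)$ is independent of $n$.

This ratio tends to zero, by a standard argument; compare \cite{ChG}. For the twisted operator $D$, write
$$\eta=\pi^{-1/2}\int_0^\infty s^{-1/2}\operatorname{Tr}\big(De^{-sD^2}\big)\,ds.$$
The corresponding pointwise trace on $\Hy$ is zero, by reflection symmetry. Since the injectivity radii tend to infinity, the integral over $[0,T]$ is $o(\mathrm{Vol})$ for each $T$. The rest is at most $\operatorname{Tr}e^{-TD^2}$ in absolute value. After division by the volume, this converges to the pointwise heat trace on $\Hy$. The latter tends to zero as $T\to\infty$, because $\Hy$ has no nonzero $L^2$ harmonic forms.

We conclude that $\eta(M';z_0)=0$ for every finite cover $M'$ of $M_1$. By Sun's theorem \cite{SunT}, we can choose $M'$ so that $\Z/3$ is a direct summand of $H_1(M';\Z)$. The Bockstein $\beta$ on $H^1(M';\Z/3)$ is then nonzero. The symmetric form $a\cup\beta b$ is therefore nonzero, so $a\cup\beta a\ne0$ for some $a$. Thus $(M',a)$ is bordant over $B(\Z/3)$ to $\pm L(3,1)$. Let $\kappa$ be the corresponding cubic character, and let $M''$ be the triple cover. Deforming $z_0$ to $1$ gives
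$$0=\eta(M'';z_0)-3\eta(M';z_0)\equiv\rho(M';\kappa)+\rho(M';\bar\kappa)\equiv\pm2/3\pmod\Z,$$
which is absurd.
\end{proof}

From now on, $M_0$, $\Sigma$ and $\chi$ are those of Theorem~\ref{signature}.

\section{Balanced norms and lattices}\label{Sec-norms}

In this section we choose the constant $\Lambda$ and the cover which will be cut and reglued.

\begin{theorem}\label{balanced}
There are $\Lambda>1$, an ample quotient $Q$, and a positive integer $m$ with the following property. Let $\alpha$ be an algebraic unit which is linked for $Q$, and whose conjugates all lie in $\Lambda^{-1}<|z|<\Lambda$. Let $F$ be the field generated by $\alpha$ and the $m$th roots of unity. Put $V=V_Q(\alpha)$ and $U=U_Q(\alpha)$, taken over $F$. Then:
\begin{enumerate}
\item there is a Euclidean norm on $V\otimes_\Q\R$ for which all the maps $p_q^\pm$ induce the same quotient norm on $U\otimes_\Q\R$;
\item there are full lattices $\mathcal V\subset V$ and $\mathcal U\subset U$ with $p_q^\pm\mathcal V=\mathcal U$ for all $q$ and both signs.
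\end{enumerate}
\end{theorem}

\subsection{Monotone forms}
Let $z\in\C^\times$. For a $\bar C$--invariant Hermitian form $J$ on $U_Q(z)$, possibly indefinite, define its \emph{flux} to be the form
$$\Phi_J(v)=\sum_{q\in Q}\big(J(p_q^+v)-J(p_q^-v)\big)$$
on $V_Q(z)$. We call $J$ \emph{monotone} if $\Phi_J\ge0$. When $|z|=1$, the intersection form $\Omega$ has zero flux. Monotone forms with nonzero flux are the obstructions to Theorem~\ref{balanced}(1).

\begin{lemma}\label{kernel}
If $z$ is linked for $Q$, then every degenerate monotone form is zero.
\end{lemma}

\begin{proof}
The contribution of an elevation to the flux is a positive multiple of $\re J(\text{mean},\text{jump})$. Let $0\ne x\in\ker J$, and let $v$ have jump $x$ at $\Sigma_Q$ and no other jump. Then $\Phi_J(v)=0$. As $\Phi_J$ is semidefinite, $v$ lies in its kernel. Pairing $v$ with classes having arbitrary jumps shows that all mean boundary values of $v$ lie in $\ker J$. These include the vectors $\Gamma_qx$, which span $U_Q(z)$.
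\end{proof}

We will use two further observations. First, suppose that $Q'$ surjects onto $Q$, and that $\kappa$ is a character of $Q'$. Pullback identifies $H^1(\Sigma_Q;\kappa z)$ with an isotypic summand of $U_{Q'}(z)$ for the deck group of $\Sigma_{Q'}\to\Sigma_Q$. It is an orthogonal summand for every invariant form. Classes on $N_Q$ also pull back, and their boundary values agree with the pulled-back values up to roots of unity. So a monotone form restricts to a monotone form on this summand.

Second, we have the elementary part of the inertia theorem \cite{OS}.

\smallskip
\noindent(I) \emph{If $J$ is Hermitian and $\re J(Bx,x)\ge0$ for all $x$, then $J\ge0$ on the spectral subspace of $B$ for the open right half-plane, and $J\le0$ on that for the open left half-plane.}
\smallskip

\noindent Indeed, $J(e^{sB}x)$ is nondecreasing in $s$, and tends to zero at one end.

\begin{lemma}\label{local}
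There are an ample quotient $Q_1$ and a neighborhood $\mathcal N$ of $z_0$ such that, for $z\in\mathcal N$, every monotone form on $U_{Q_1}(z)$ is zero if $|z|\ne1$, and is a real multiple of $\Omega$ if $|z|=1$.
\end{lemma}

\begin{proof}
On a small arc of the unit circle about $z_0$, the form $\mathsf S$ has nonzero signature, and $\Gamma(z)$ is skew-adjoint for $\mathsf S$. So $\Gamma(z)$ has a purely imaginary eigenvalue; otherwise the space would be a sum of two $\mathsf S$--isotropic subspaces.

Since $z_0$ is transcendental, the eigenvalues and generalized eigenspaces of $\Gamma(z)$ vary holomorphically near $z_0$. Hence one branch $\mu(z)$ is purely imaginary on the whole arc. Let $E(z)$ be its generalized eigenspace. The branch is not constant. If it were, its eigenvectors would give classes whose boundary values have the fixed ratio $(\mu+\frac12)/(\mu-\frac12)$. Then $H^1(M_0;\chi'z)$ would be nonzero for a fixed character $\chi'$ and infinitely many $z$.

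As $\mu$ is algebraic over $\Q(z)$, it follows that $\mu'(z_0)\ne0$. Shrinking the arc, we find that near it $\re\mu(z)$ has the sign of $\varepsilon\log|z|$ for a fixed $\varepsilon=\pm1$. On the arc, $\Omega$ is nondegenerate on $E(z)$, with constant signature. Near the complex conjugate arc, the branch $\overline{\mu(\bar z)}$ has real part with the same sign $\varepsilon\log|z|$. On that arc its generalized eigenspace $E'(z)=\overline{E(\bar z)}$ has the opposite signature, because $\Omega(\bar x)=-\Omega(x)$.

Choose a root of unity $\zeta$ with $\zeta z_0$ in the interior of the conjugate arc. Choose an ample $Q_1$ through which $\chi$ and $\zeta^\phi$ factor.

Let $J$ be monotone at $z_0$. On the summand $H^1(\Sigma;\chi z_0)$, write $J(x,y)=\Omega(x,cy)$, where $c$ is self-adjoint for $\Omega$. Monotonicity says that
$$\re\mathsf S(x,icx)=\re J(\Gamma(z_0)x,x)\ge0.$$
If $c$ had no real eigenvalue, its spectral subspaces for the upper and lower half-planes would each have half the dimension. By (I), the nondegenerate form $\mathsf S$ would have signature zero. So $J-r\Omega$ is degenerate for some real $r$, and Lemma~\ref{kernel} gives $J=r\Omega$.

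Suppose that the assertion fails along a sequence $z_n\to z_0$, with monotone forms $J_n$. All the spaces and maps vary continuously near $z_0$, so limits of the $J_n$ are monotone. If $|z_n|=1$ for infinitely many $n$, subtract multiples of $\Omega$ and rescale, so that the $J_n$ are unit vectors orthogonal to $\Omega$ in the space of forms. A limit contradicts the previous paragraph.

Otherwise we may assume that $\log|z_n|$ has constant nonzero sign and that $J_n\to\pm\Omega$. By (I), the forms $J_n$ are semidefinite with one and the same sign on $E(z_n)$ and on $E'(\zeta z_n)$. Hence $\Omega$ is definite with the same sign on $E(z_0)$ and on $E'(\zeta z_0)$. But these nonzero spaces have opposite signatures.
\end{proof}

\subsection{Proof of Theorem \ref{balanced}}
Let $d$ be the number in Theorem~\ref{ample} for $Q_1$. Choose $m$ and $\Lambda>1$ so that the rotations of $\mathcal N$ by $m$th roots of unity cover $\Lambda^{-1}<|z|<\Lambda$. Arrange also that $m$ is divisible by two distinct primes greater than $d$. Let $Q$ be an ample quotient through which $Q_1$ and $\phi\bmod m$ factor.

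\emph{The norm.} Let $z$ be a conjugate of $\alpha$, and let $J$ be monotone on $U_Q(z)$. For some $m$th root of unity $\zeta$, we have $\zeta z\in\mathcal N$. By Lemma~\ref{local}, $J$ vanishes on the orthogonal summand $U_{Q_1}(\zeta z)$, after subtracting a multiple of $\Omega$ if $|z|=1$. Since $z$ is linked, Lemma~\ref{kernel} applies. Thus every monotone form at $z$ has zero flux.

Consider the linear map $P\mapsto(p_1^+)_*P-(p_1^-)_*P$ on $Q$--invariant symmetric $2$--tensors of $V\otimes_\Q\R$. Suppose that its kernel contains no positive definite tensor. Separating the kernel from the positive cone gives a real quadratic form on $U\otimes_\Q\R$, which we may take to be $\bar C$--invariant, whose flux is nonnegative and nonzero. Extend it to a Hermitian form on
$$U\otimes_\Q\C=\bigoplus_{\sigma\colon F\to\C}U_Q(\sigma\alpha).$$
Its flux is semidefinite, and vanishes on every summand $V_Q(\sigma\alpha)$ by the previous paragraph. So it vanishes identically, a contradiction. A positive definite tensor in the kernel has the same image under all $p_q^\pm$. Its inverse is the required Euclidean structure.

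\emph{The lattices.} Start with arbitrary full $\mathcal O_F$--lattices in $V$ and $U$. They have the required property at all but finitely many primes. It suffices to construct suitable lattices over each localization $\mathcal O_{\mathfrak p}$.

The $m$th roots of unity have more than $d$ distinct residues modulo $\mathfrak p$, and $\alpha$ is a unit. So for some such root $\zeta$, the residue of $\zeta\alpha$ is linked for $Q_1$. With this twist, $H^2(N_{Q_1})$ vanishes over the residue field. It then vanishes over $\mathcal O_{\mathfrak p}$, since $N_{Q_1}$ is homotopy equivalent to a $2$--complex. Hence all classes in $H^1(N_{Q_1})$ lift from the residue field. By Nakayama's lemma, every boundary restriction for $Q_1$ is surjective over $\mathcal O_{\mathfrak p}$. Pulling back gives finitely generated submodules $\mathcal V_0\subset V$ and $0\ne\mathcal U_0\subset U$ with $p_q^\pm\mathcal V_0=\mathcal U_0$ for all $q$ and both signs.

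Let $\mathcal V_1$ consist of the classes all of whose jumps lie in $\mathcal U_0$. It is finitely generated and $Q$--invariant. The module
$$\mathcal U_{\mathfrak p}=p_q^\pm(\mathcal V_0+\mathcal V_1)=\mathcal U_0+p_q^\pm\mathcal V_1$$
is independent of $q$ and of the sign. It contains every $\Gamma_q\mathcal U_0$, so it spans $U$. Let $\mathcal V_{\mathfrak p}$ consist of the classes with all boundary values in $\mathcal U_{\mathfrak p}$. A class is determined by its boundary values, so this is a full lattice. It contains $\mathcal V_0+\mathcal V_1$, and therefore maps onto $\mathcal U_{\mathfrak p}$ under every $p_q^\pm$. \qed

\section{Matching of boundary values}\label{Sec-match}

The following lemma turns the norms and lattices into an exact finite solution. It involves no topology.

\begin{lemma}\label{matching}
Let $\mathcal V$ and $\mathcal U$ be full lattices in Euclidean spaces, and let $p_1^\pm,\dots,p_n^\pm\colon\mathcal V\to\mathcal U$ be surjective homomorphisms. Suppose that each induces the given norm as quotient norm, and that any two of them are jointly surjective over $\R$. Define
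$$\partial v=\sum_{j=1}^n\big([p_j^+v]-[p_j^-v]\big)$$
in the free abelian group on the set $\mathcal U$. Then every $v_0\in\mathcal V$ belongs to a finite list $v_0,\dots,v_r$ in $\mathcal V$, repetitions allowed, with $\sum_i\partial v_i=0$.
\end{lemma}

\begin{proof}
Suppose not. Then $-\partial v_0$ is not a nonnegative rational combination of vectors $\partial v$. For every $R$, Farkas' lemma gives a function $\psi_R\colon\mathcal U\to\R$, extended linearly, such that
$$\psi_R(\partial v_0)>0,\qquad\psi_R(\partial v)\ge0\quad\text{for }|v|\le R.$$

We first bound its growth. Let $p$ be one of the $2n$ maps, and let $x\in\mathcal U$. The shortest real preimage of $x$ has norm $|x|$ and lies in $(\ker p)^\perp$. For any other map $p'$, joint surjectivity gives $(\ker p)^\perp\cap(\ker p')^\perp=0$. So $p'$ shortens that preimage by a definite factor. We can round the preimage, with bounded error, to a lattice point in the same fiber of $p$. Hence there are $\kappa<1$ and $r_0$ such that, for $|x|>r_0$, some $v\in\mathcal V$ satisfies
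$$pv=x,\qquad|v|\le2|x|,\qquad|p'v|\le\kappa|x|\quad\text{for the other maps }p'.$$
Using this with $p=p_1^+$ and with $p=p_1^-$, we get
$$|\psi_R(x)|\le2n\max_{|y|\le\kappa|x|}|\psi_R(y)|\qquad(r_0<|x|\le R/2).$$
Let $B\subset\mathcal U$ be a finite set containing the ball of radius $r_0$ and all the $p_j^\pm v_0$. By iteration, there is a constant $c$ independent of $R$ such that
\begin{equation}\label{growth}
|\psi_R(x)|\le c(1+|x|)^c\max_B|\psi_R|\qquad(|x|\le R/2).
\end{equation}

Call a function $\psi$ \emph{null} if $\psi(\partial v)=0$ for all $v\in\mathcal V$. Subtracting a null function does not affect the hypotheses on $\psi_R$, so \eqref{growth} remains valid. We may thus assume that $\psi_R|_B$ is orthogonal to the restrictions of all null functions. It is nonzero, since $\psi_R(\partial v_0)>0$, and we scale it to have norm one. By \eqref{growth}, a subsequence converges pointwise to a function $\psi$ of polynomial growth. This function is not null, and $\psi(\partial v)\ge0$ for all $v$.

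Now average against a Gaussian. Let $l$ be the common rank of the kernels. Poisson summation on the fibers of $p$ gives
$$\sum_{v\in\mathcal V,\ pv=x}e^{-\pi|v|^2/s^2}=s^l\,\frac{\operatorname{covol}\mathcal U}{\operatorname{covol}\mathcal V}\,e^{-\pi|x|^2/s^2}\big(1+O(e^{-c's^2})\big)$$
as $s\to\infty$, uniformly in $x$, for some $c'>0$. The main term is the same for all $2n$ maps. Since $\psi$ has polynomial growth, it follows that
$$\sum_{v\in\mathcal V}e^{-\pi|v|^2/s^2}\,\psi(\partial v)\longrightarrow0.$$
Each term is nonnegative and nondecreasing in $s$. So $\psi$ is null, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{Sec-proof}

Take $\Lambda$ and $Q$ from Theorem~\ref{balanced}. Let $\alpha$ be an algebraic unit whose conjugates lie in $\Lambda^{-1}<|z|<\Lambda$. We first construct a \emph{block} for $\alpha$. This means a finite cover of $M$, an embedded two-sided quasi-Fuchsian surface $\Theta$ in it, and a nonzero class in $H^1(\,\cdot\,;\alpha)$ on the manifold cut along $\Theta$ which vanishes on both copies of $\Theta$.

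Choose a root of unity $\xi$ such that $\xi\alpha$ is strongly linked for $Q$. Apply Theorem~\ref{balanced} to $\xi\alpha$. The maps $p_q^\pm$, with one $q$ chosen for each elevation, satisfy the hypotheses of Lemma~\ref{matching}. Since $\Sigma$ is nonseparating, the component of $N_Q$ containing $\Sigma_Q^+$ has another boundary component. Choose $v_0\in\mathcal V$ which vanishes on $\Sigma_Q^+$ and is nonzero on that other component. Let $v_0,\dots,v_r$ be the list given by Lemma~\ref{matching}.

Take one copy of $N_Q$ for each $v_i$. The equation $\sum_i\partial v_i=0$ pairs the positive boundary components with the negative ones, so that paired components carry equal values. Glue them by their identifications with $\Sigma_Q$. These identifications commute with the projection to $M_0$, so the result is a finite cover of $M_0$, possibly disconnected. By Mayer--Vietoris, the classes $v_i$ are restrictions of a single class on it.

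Let $\Theta$ be the image of $\Sigma_Q^+$ from the copy labeled $v_0$, and keep the component containing $\Theta$. This is a block for $\xi\alpha$. Pass to the cyclic cover on which $\xi^\phi$ is trivial, and choose one elevation of $\Theta$. Pullback is injective on cohomology, so we obtain a block for $\alpha$.

Now let $A$ be as in Theorem~\ref{main}. For each eigenvalue of $A$, take $n+1$ copies of a block for it. Let $\Theta_1,\dots,\Theta_s$ be the surfaces in all these blocks, regarded as immersed in $M$. Choose $\tau\in\pi_1(M)$ with $\phi(\tau)=1$. By the Klein combination theorem, $\tau$ and suitable distant conjugates of the groups $\pi_1(\Theta_i)$ generate their free product $H$, which is convex cocompact. The surfaces $\Theta_i$ and a loop representing $\tau$ embed disjointly in $\Hy/H$.

By separability and virtual retraction, they embed disjointly in a finite cover $M^*$ of $M$ whose group retracts onto $H$. The retraction shows that the classes $[\Theta_i]$ are linearly independent in $H_2(M^*;\Q)$. Hence the complement of the surfaces is connected.

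Cut $M^*$ and the $i$th block along $\Theta_i$ and reglue them crosswise, for every $i$. The result is a connected finite cover $M'$ of $M$ whose group contains $\tau$. Its fiber is therefore a connected cover $S'$ of $S$, and its monodromy $f'$ is a lift of $f$. The class on each block extends by zero, and classes from different blocks are linearly independent. Thus $\dim H^1(M';\alpha)\ge n+1$ for every eigenvalue $\alpha$ of $A$.

By the Wang sequence, the eigenspace of $f'^*$ on $H^1(S';\C)$ for $\alpha$ has dimension at least $n$. The choice between $\alpha$ and $\alpha^{-1}$ is immaterial here, because $f'^*$ is symplectic. Since $A$ is diagonalizable, its transpose is conjugate over $\Q$ to the restriction of $f'^*$ to an invariant subspace. Dualizing gives the required surjection.

Finally, replace $\pi_1(S')$ by a finite-index characteristic subgroup of $\pi_1(S)$ contained in it. The new cover is regular, $f'$ lifts to it, and its rational first homology surjects equivariantly onto that of $S'$. This proves the first assertion of Theorem~\ref{main}. For the second, take $A$ to be the direct sum of the companion matrices of the irreducible factors of the polynomial, with multiplicity. \qed

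\begin{proof}[Proof of Corollary \ref{iterates}]
Define $A_L\in\mathrm{GL}(nL,\Z)$ by
$$A_L(x_1,\dots,x_L)=(x_2,\dots,x_L,Ax_1).$$
Then $A_L^L$ is a direct sum of copies of $A$. So $A_L$ is diagonalizable, and its eigenvalues lie in the annulus of Theorem~\ref{main} once $L$ is large. Apply that theorem to $A_L$, raise the resulting lift to the $L$th power, and project to one summand. Every algebraic unit is an eigenvalue of the companion matrix of its minimal polynomial. Conversely, every eigenvalue of an automorphism of $H_1(S';\Z)$ is a unit.
\end{proof}

\end{document}
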